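\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vs}{\par\vspace{.1in}}
\newcommand{\noin}{\noindent}
\newcommand{\QED}{\hfill QED.\vs}

\begin{document}

\begin{center}
{\bf Zariski's Theorem On Flexible Varieties And\\
Fundamental Groups Of Smooth Surfaces In $\C^3$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{4ex}

\noin {\bf 1. Introduction.} \vs

By a theorem of Zariski \cite{Za}, the complement of a hypersurface in
$\C^n$ has the same fundamental group as its intersection with a generic
plane. Hamm and L\^e \cite{HL} and Goresky and MacPherson \cite{GM} extended
this to all smooth subvarieties and to higher homotopy groups. Kaliman
\cite{Ka} showed that, once polynomially embedded planes are admitted, a
single plane serves all members of an algebraic family of hypersurfaces.

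Such theorems reduce the question of which groups are fundamental groups of
algebraic varieties to the study of simpler objects. Linear sections do only
part of this reduction. They lower the dimension, but they do not lower the
codimension, and the plane curves they produce are in general singular.
We prove that polynomial mappings remove both defects. \vs

{\bf Theorem A.} {\sl The fundamental group of any smooth connected complex
quasi-projective variety is the fundamental group of a smooth connected
surface $\{f(x,y,z)=0\}$ in $\C^3$.} \vs

{\bf Theorem B.} {\sl The fundamental group of the complement of any
algebraic hypersurface in $\C^n$ is the fundamental group of the complement
of a nonsingular algebraic curve in $\C^2$.} \vs

Thus Serre's problem of describing the quasi-projective groups is equivalent
to the same problem for one equation in three variables. For example, every
finite group, every closed orientable surface group and the non-residually
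finite groups of Toledo \cite{To} occur for smooth surfaces in $\C^3$. In
contrast, a smooth surface in $\mathbb{P}^3$ is simply connected, and so is a
smooth fiber of a tame polynomial on $\C^3$ \cite{Br}. Likewise, the
complement of a smooth plane curve which is not an atypical fiber at infinity
has an abelian fundamental group (see \cite[Proposition 5]{Ok}).

Theorem A is the case $d=2$ of a statement on homotopy types (Theorem 5.2).
Every smooth connected quasi-projective variety $Y$ receives a $d$-connected
morphism from a smooth $d$-dimensional complete intersection in
$\C^{\lceil 3d/2\rceil}$. Generic sections and projections give this with
$\C^{2d+1}$ as the ambient space.

Both results follow from an extension of the theorems of Zariski, Lefschetz
and Kaliman in which $\C^n$ is replaced by an arbitrary flexible variety $X$,
that is, by a smooth variety whose tangent spaces are spanned by the orbits of
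actions of the additive group $\C_+$ \cite{AF}. A morphism
$\varphi:\C^k\to X$ is null-homotopic. Hence for $Y\subset X$ the mapping
$\varphi^{-1}(Y)\to Y$ factors through the homotopy fiber $F(Y)$ of the
embedding $Y\hookrightarrow X$, and it is $F(Y)$ that one may hope to
approximate. For $X=\C^n$ one has $F(Y)\simeq Y$. \vs

{\bf Theorem C.} {\sl Let $X$ be flexible, or irreducible and covered by open
subsets isomorphic to $\C^n$. Let $Y_1,\dots,Y_s$ be smooth locally closed
subvarieties of $X$ of pure codimensions $c_i\le k$. Then there is a morphism
$\varphi:\C^k\to X$, transversal to all $Y_i$, such that each mapping
$\varphi^{-1}(Y_i)\to F(Y_i)$ is $(k-c_i)$-connected. Furthermore, for every
algebraic family of hypersurfaces $H_p\subset X$ there is a morphism
$\varphi:\C^2\to X$ such that
$\pi_1(\C^2-\varphi^{-1}(H_p))\cong\pi_1(F(X-H_p))$ for all $p$.} \vs

This applies, for instance, to homogeneous spaces of connected semisimple
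groups, to smooth complete toric and spherical varieties, and to all smooth
projective rational surfaces.

Here is an outline of the argument. A composition of $N$ actions of $\C_+$
defines a morphism $\Phi:\C^N\to X$, and a point of the fiber $\Phi^{-1}(x)$
gives a path from $\Phi(0)$ to $x$. We show that for suitable long
compositions {\sl every} fiber, with a subset of large codimension removed,
approximates the space of such paths. There are three steps. \vs

\noin (1) Lengthening the composition decreases the number of components of
the fibers, until they are connected (for simply connected $X$). \vs

\noin (2) After one more lengthening the fundamental group of each fiber maps
onto $\pi_2(X)$. \vs

\noin (3) If two compositions approximate the path spaces in degrees up to
$a\ge1$ and $b\ge1$, then their concatenation does so in degrees up to $a+b$.
\vs

Step (3) is the main point. It works because the parameters form an affine
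space whichever end of the path is kept fixed. It follows that $\Phi^{-1}(Y)$
approximates $F(Y)$, and the known theorems in $\C^N$ give Theorem C. For
Theorem B we take for $X$ the complement of the singular locus of the
hypersurface. For Theorem A we show that every smooth connected
quasi-projective variety is homotopy equivalent to a smooth principal divisor
in a $2$-connected flexible variety.

The closest earlier results known to us are the following. Lefschetz theorems
for homogeneous projective varieties, in a range bounded by the coampleness,
are in \cite{SV}. Koll\'ar \cite{Ko} obtained surjections of fundamental
groups from rational curves in rationally connected varieties, and step (1)
is in the spirit of his work. Compositions of $\C_+$-actions are Gromov's
composed sprays \cite{Gr}; they were used for transversality in \cite{AF}. The
ambient variety for Theorem A is an affine modification in the sense of
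Kaliman and Zaidenberg \cite{KZ}, who proved its flexibility in the case of
the hypersurface $uv=f(x)$. Asok, Dubouloz and {\O}stv{\ae}r \cite{ADO}
identified such modifications with suspensions, and the related
subellipticity of blowups is proved in \cite{KKT}.

Section 2 fixes notation and lists the results we quote. Steps (1)--(3)
occupy section 3. In section 4 we construct the flexible varieties needed for
the applications, and in section 5 we prove Theorems A, B and C. \vs

\noin {\bf 2. Terminology and Notation.} \vs

Varieties are complex and separated. Topological notions refer to the
classical topology, and fibrations are Hurewicz fibrations. If $Z$ and $Y$ are
spaces over $X$ we write $Z_Y=Z\times_XY$; in particular, $Z_x$ is the fiber
over $x$. A mapping is {\sl $m$-connected} if, for all base points, it is
bijective on $\pi_i$ for $i<m$ and surjective on $\pi_m$. Relative homology of
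a mapping means that of its mapping cylinder. \vs

{\bf Definition 2.1} A smooth irreducible variety $X$ of positive dimension is
{\sl flexible} if each of its tangent spaces is spanned by the velocity vectors
of algebraic $\C_+$-actions on $X$. A {\sl word} of length $N$ is a family of
automorphisms
$$g(t)=\exp(t_N\xi_N)\circ\dots\circ\exp(t_1\xi_1),\qquad t\in\C^N,$$
where the $\xi_i$ are the vector fields of algebraic $\C_+$-actions. \vs

{\bf Remark 2.2} A smooth irreducible $X$ of positive dimension is flexible if
the group generated by the $\C_+$-actions is transitive. Indeed, then
$t\mapsto g(t)x$ is surjective for some word \cite[Proposition 1.5]{AF}, and
hence is a submersion at some point. Its partial derivatives are velocity
vectors of conjugates of the actions $\xi_i$. So one tangent space is spanned
as required, and by transitivity all of them are. \vs

{\bf Definition 2.3} We denote by $\Pi(x,y)$ the space of paths in $X$ from $x$
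to $y$, and by $\Pi(x,\cdot)$ and $\Pi(\cdot,y)$ the contractible spaces of
paths with one free end. They are fibered over $X$ by the free end. For
$Y\subset X$ the {\sl homotopy fiber} is $F(Y)=\Pi(x_0,\cdot)_Y$. It is
fibered over $Y$ with fiber the loop space $\Omega X$. If
$\varphi:\C^k\to X$ and $\varphi(0)=x_0$, the {\sl comparison mapping}
$\varphi^{-1}(Y)\to F(Y)$ sends $t$ to the path $s\mapsto\varphi(st)$,
$0\le s\le1$. Moving the origin of $\C^k$ changes it only by a homotopy and by
a homotopy equivalence of homotopy fibers. In this sense it is compatible with
restriction to affine subspaces and with composition by mappings
$\C^l\to\C^k$. \vs

We use the following known facts. \vs

\noin (a) If $Z$ is a closed subvariety of codimension at least $e$ in a smooth
variety $M$, then $M-Z\hookrightarrow M$ is $(2e-1)$-connected. For $e=1$ and
connected $M$ the kernel on $\pi_1$ is normally generated by the meridians of
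the divisorial components of $Z$. \vs

\noin (b) A morphism of varieties is a locally trivial topological bundle over
a dense Zariski open subset of the target \cite[Corollaire 5.1]{Ve}. In
particular, the number of connected components of its fibers is bounded. \vs

\noin (c) Let $G\to A$ be a smooth surjective morphism of smooth connected
varieties with connected fibers. Then
$\pi_1(G_a)\to\pi_1(G)\to\pi_1(A)\to1$ is exact for every $a$ in an open set
as in (b) \cite[Lemma 1.5]{No}. \vs

\noin (d) Let $V\subset\C^N$ be a smooth locally closed subvariety of pure
codimension $c\le k$. A generic affine subspace $L$ of dimension $k$ is
transversal to $V$, and $L\cap V\hookrightarrow V$ is $(k-c)$-connected
(\cite{HL}, \cite[Part II, 1.2 and 5.1]{GM}). \vs

\noin (e) A {\sl family of hypersurfaces} $\{H_p\}$ in a variety $X$ is a closed
subvariety of the product of $X$ and a parameter variety, all of whose fibers
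$H_p$ are hypersurfaces. For such a family in $\C^N$, $N\ge3$, there is a
polynomial embedding $\psi:\C^2\to\C^N$ which induces an isomorphism
$\pi_1(\C^2-\psi^{-1}(H_p))\to\pi_1(\C^N-H_p)$ for every $p$
\cite[Theorem 5.4]{Ka}. \vs

\noin {\bf 3. An algebraic model of the path fibration.} \vs

{\bf Definition 3.1} Let $X$ be flexible and $e\ge2$. A {\sl kernel of depth
$e$} consists of a word $g$ of length $N$ and a Zariski open subset
$K\subset X\times\C^N$ with two properties. \vs

\noin (1) The morphism $\Psi:K\to X\times X$, $(x,t)\mapsto(x,g(t)x)$, is
smooth and surjective. \vs

\noin (2) For all $x,y\in X$ the sets
$$K(x,\cdot)=\{t\mid(x,t)\in K\},\qquad
K(\cdot,y)=\{t\mid(g(t)^{-1}y,t)\in K\}$$
have complements of codimension at least $e$ in $\C^N$. \vs

\noin Put $K(x,y)=\Psi^{-1}(x,y)$. The kernel is {\sl $a$-connected} if for all
$x,y$ the mapping $K(x,y)\to\Pi(x,y)$ which sends $t$ to the path
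$s\mapsto g(st)x$ is $a$-connected. \vs

Kernels are the tool for proving \vs

{\bf Theorem 3.2} {\sl Let $X$ be flexible and $m\ge1$. There are a morphism
$\Phi:\C^N\to X$ with $N>m$ and a Zariski open set $W\subset\C^N$, whose
complement has codimension greater than $m$, such that $\Phi|_W$ is smooth and
surjective and the comparison mapping
$W\cap\Phi^{-1}(x)\to\Pi(\Phi(0),x)$ is $m$-connected for every $x\in X$.} \vs

Our morphisms are not proper and need not be fibrations. The first three
lemmas show that smoothness is an adequate substitute. In them $X$ is any
smooth connected variety. We call a space $Z$ over $X$ {\sl tame} if its
projection factors as $Z\to A\to X$, where $A\to X$ is a smooth morphism of
varieties and $Z\to A$ is a fibration. \vs

{\bf Lemma 3.3} {\sl Let $U\subset X$ be Zariski open and let $S\subset U$ be a
closed smooth subvariety of positive codimension. Let $\hat U\to U$ be the real
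oriented blowup along $S$, and let $E=\partial\hat U$, the normal sphere bundle
of $S$. For every tame $Z$ the embedding $Z_{U-S}\hookrightarrow Z_{\hat U}$ is
a homotopy equivalence, and the square
$$\begin{array}{ccc} Z_E&\longrightarrow&Z_{\hat U}\\
\downarrow&&\downarrow\\ Z_S&\longrightarrow&Z_U\end{array}$$
is a homotopy pushout.} \vs

{\sl Proof.} First let $Z=A$. A submersion is locally a projection, so
$A_{\hat U}$ is the real oriented blowup of the manifold $A_U$ along the
submanifold $A_S$. It is a manifold with boundary $A_E$ and interior $A_{U-S}$,
and $A_U$ is obtained from it by collapsing the fibers of $A_E\to A_S$. Both
claims follow from the existence of a collar. In general the diagram for $Z$ is
the pullback of the diagram for $A$ along the fibration $Z_U\to A_U$. Such a
pullback preserves homotopy equivalences and, by the second cube theorem
\cite{Ma}, homotopy pushouts. \QED

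Given finitely many tame spaces, (b) and Noetherian induction give Zariski open
sets
$$\emptyset=U_0\subset U_1\subset\dots\subset U_l=X \eqno(3.1)$$
such that each $S_j=U_j-U_{j-1}$ is smooth and connected and all the given
spaces are fibrations over $S_j$. For $j\ge2$ they are then also fibrations over
the normal sphere bundle $E_j$ of $S_j$. \vs

{\bf Lemma 3.4} {\sl Let $h:Z\to Z'$ be a mapping of tame spaces over $X$. If
$h_x:Z_x\to Z'_x$ is $m$-connected for every $x$, then $h$ is $m$-connected.}
\vs

{\sl Proof.} Over $S_j$ and over $E_j$ we have a mapping of fibrations which is
$m$-connected on the fibers, and hence is $m$-connected. A mapping of homotopy
pushouts is $m$-connected if its three constituents are \cite[6.7.9]{tD}. By
Lemma 3.3 and induction on $j$, the mapping $h$ is $m$-connected over $U_j$.
\QED

{\bf Lemma 3.5} {\sl Let $A,B\to X$ be smooth morphisms, let $P,Q\to X$ be
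fibrations, and let $\alpha:A\to P$ and $\beta:B\to Q$ be $M$-connected
mappings over $X$. Suppose that $\alpha_x$ is $a$-connected and $\beta_x$ is
$b$-connected for every $x$. Then for every local system ${\cal L}$ of abelian
groups on $P\times_XQ$
$$H_i(P\times_XQ,\,A\times_XB;\,{\cal L})=0\qquad
\mbox{for } i\le\min(a+b,M).$$}

{\sl Proof.} The four spaces in the square
$$\begin{array}{ccc} A\times_XB&\longrightarrow&A\times_XQ\\
\downarrow&&\downarrow\\ P\times_XB&\longrightarrow&P\times_XQ\end{array}
\eqno(3.2)$$
are tame. For a space $Y$ over $X$, pull (3.2) back to $Y$, take singular
chains with coefficients induced from ${\cal L}$, and denote by $T_*(Y)$ the
homology of the iterated mapping cone of this square of complexes. Call $Y$
{\sl good} if $T_i(Y)=0$ for $i\le a+b+1$. We claim that $X$ is good.

A point $x$ is good. Indeed, $T_*(x)$ is the homology of the product of pairs
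$(P_x,A_x)\times(Q_x,B_x)$. Up to weak equivalence the factors are CW pairs
whose relative cells have dimension at least $a+1$ and $b+1$ respectively. So
the relative cells of the product have dimension at least $a+b+2$.

Choose (3.1) for the four spaces. The manifolds $S_j$ and $E_j$ are good.
Indeed, over either of them (3.2) is a square of fibrations, and the filtration
by the skeleta of a triangulation gives a spectral sequence converging to $T_*$
whose term $E^1_{p,q}$ is a sum of groups $T_q(x)$, one for each $p$-simplex.

The squares of Lemma 3.3 are functorial in $Z$. Hence they give exact
Mayer--Vietoris sequences
$$T_i(S_j)\oplus T_i(U_{j-1})\to T_i(U_j)\to T_{i-1}(E_j).$$
By induction every $U_j$ is good, which proves the claim.

The mapping $A\times_XQ\to P\times_XQ$ is the pullback of $\alpha$ along the
fibration $P\times_XQ\to P$, so it is $M$-connected. The exact sequence
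$$T_{i+1}(X)\to H_i(P\times_XB,A\times_XB)\to H_i(P\times_XQ,A\times_XQ)$$
shows that its middle term vanishes for $i\le\min(a+b,M)$. For the same reason
as before, $P\times_XB\to P\times_XQ$ is $M$-connected. The exact sequence of
the triple now gives the conclusion. \QED

From now on $X$ is flexible and all kernels have a fixed depth $e\ge2$. We
regard $K(x,\cdot)$ and $K(\cdot,y)$ as varieties over $X$ by means of
$t\mapsto g(t)x$ and $t\mapsto g(t)^{-1}y$. These morphisms are base changes
of $\Psi$. Hence they are smooth and surjective, and their fibers over $z$ are
$K(x,z)$ and $K(z,y)$. By (a), both varieties are $(2e-2)$-connected.

The {\sl product} of kernels $(g,K)$ and $(g',K')$ is given by the word
$g'(t')\circ g(t)$ and the set
$$KK'=\{(x,t,t')\mid(x,t)\in K,\ (g(t)x,t')\in K'\}.$$
It is again a kernel of depth $e$. Property (1) holds since
$KK'\to X\times X\times X$ is smooth and surjective, and (2) follows by
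counting dimensions. We have
$$KK'(x,y)=A\times_XB,\qquad\mbox{where }A=K(x,\cdot),\ B=K'(\cdot,y).
\eqno(3.3)$$
Put $P=\Pi(x,\cdot)$ and $Q=\Pi(\cdot,y)$, so that $P\times_XQ=\Pi(x,y)$ by
concatenation. The paths of Definition 3.1 define mappings $\alpha:A\to P$ and
$\beta:B\to Q$ over $X$. The mapping $\alpha\times_X\beta$ is homotopic to the
mapping $KK'(x,y)\to\Pi(x,y)$ of Definition 3.1, since the broken line from $0$
through $(t,0)$ to $(t,t')$ can be straightened linearly. We keep this notation
in Lemmas 3.7--3.9. \vs

{\bf Lemma 3.6} {\sl There is a kernel of depth $e$ and of length at least
$e$.} \vs

{\sl Proof.} For a word $g$ let $R\subset X\times\C^N$ be the set where $\Psi$
is smooth, that is, where $t\mapsto g(t)x$ is a submersion. Let $\nu(g)$ be the
least codimension of the complements of the sets $R(x,\cdot)$ and
$R(\cdot,y)$. The mapping $(t,t')\mapsto g'(t')g(t)x$ is a submersion as soon
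as $(x,t)\in R$ {\sl or} $(g(t)x,t')\in R'$. Hence the concatenation of $g$ and
$g'$ has $\nu\ge\nu(g)+\nu(g')$.

By Noetherianity, finitely many fields $\xi_i$ span all tangent spaces of $X$.
For the word formed by them $R\supset X\times\{0\}$, so $\nu\ge1$. Repeat this
word $e$ times. The resulting set $R$ has all the properties of a kernel
except possibly surjectivity. The images of $R(x,\cdot)$ and $R(\cdot,y)$ in $X$
are nonempty and Zariski open, so they meet. Therefore the product $RR$ is a
kernel. \QED

Let $d(K)$ be the largest number of components of a fiber $K(x,y)$. It is
finite by (b). \vs

{\bf Lemma 3.7} {\sl If $X$ is simply connected, then
$d(KK')\le\max(1,d(K)-1)$.} \vs

{\sl Proof.} Let $U\subset X$ be a dense Zariski open set over which $A$ is a
bundle. The components of its fibers form a covering of $U$ of some degree
$\delta\le d(K)$. This covering is connected since $A_U$ is irreducible. The
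variety $A\times_XB$ is smooth over $X$, so it has as many components as its
dense open subset $A_U\times_UB_U$. As $B_U$ is connected, these components
correspond to the orbits of $\pi_1(B_U)$ on the $\delta$ sheets.

Suppose that there are $\delta$ orbits, so that $\pi_1(B_U)$ acts trivially.
The morphism $B\to X$ has a local holomorphic section near every point. Hence
every meridian of $X-U$ is conjugate to an element of the image of
$\pi_1(B_U)$, and so acts trivially. These meridians normally generate
$\pi_1(U)$. Thus $\delta=1$. \QED

{\bf Lemma 3.8} {\sl If $X$ is simply connected and $d(K)=1$, then $KK'$ is
$1$-connected.} \vs

{\sl Proof.} The spaces $KK'(x,y)$ and $\Pi(x,y)$ are connected, so only
surjectivity on $\pi_1$ has to be checked. Take $U$ as above, $z\in U$ and
$b\in B_z$. Then $A_z\times\{b\}\subset KK'(x,y)$, and concatenation with
$\beta(b)$ is a homotopy equivalence $P_z\to\Pi(x,y)$. So it is enough to show
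that $\pi_1(A_z)\to\pi_1(P_z)$ is surjective. Since
$\pi_1(P_z)\cong\pi_2(P,P_z)\cong\pi_2(X,z)$, this follows once every class in
$\pi_2(X,z)$ is represented by a mapping of a disc
$\sigma:(D,\partial D)\to(X,z)$ which lifts to $A$.

By transversality we may assume that $\sigma^{-1}(X-U)$ is finite. Surround its
points by disjoint small discs, and lift $\sigma$ over them using local
sections of $A\to X$. Join these discs to one point of $\partial D$ by arcs
which are otherwise disjoint. The lift extends over the arcs because the
bundle $A_U\to U$ has connected fibers. The complement of the open small discs
is mapped into $U$, and it deformation retracts onto the union of the arcs and
the small circles. Hence the lift extends to $D$. \QED

{\bf Lemma 3.9} {\sl Let $X$ be simply connected, let $K$ be $a$-connected and
let $K'$ be $b$-connected, where $a,b\ge1$. Then $KK'$ is
$\min(a+b,2e-1)$-connected.} \vs

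{\sl Proof.} Put $G=A\times_XB$ and $j=\min(a+b,2e-1)\ge2$. All fibers $A_z$
and $B_z$ are connected, and so is $G$. We show first that $\pi_1(G)$ is
abelian. Take a generic $z\in X$ and a base point in $A_z\times B_z\subset G$.
Since $A$ is simply connected, (c) applied to $G\to A$ shows that $\pi_1(B_z)$
maps onto $\pi_1(G)$. Symmetrically, $\pi_1(A_z)$ maps onto $\pi_1(G)$. These
two groups commute in $\pi_1(A_z\times B_z)$, so $\pi_1(G)$ is abelian.

The varieties $A,B$ are $(2e-2)$-connected and $P,Q$ are contractible. So
$\alpha$ and $\beta$ are $(2e-1)$-connected, and Lemma 3.5 gives
$$H_i(\Pi(x,y),G;{\cal L})=0\qquad\mbox{for }i\le j.$$
For ${\cal L}=\Z$ we see that $G\to\Pi(x,y)$ is an isomorphism on $H_1$. The
group $\pi_1(\Pi(x,y))\cong\pi_2(X)$ is also abelian, so the mapping is an
isomorphism on $\pi_1$. Now take for ${\cal L}$ the group ring of this group,
and apply the relative Hurewicz theorem to the universal coverings. \QED

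{\sl Proof of Theorem 3.2.} Put $e=m+1$, and suppose first that $X$ is simply
connected. Take a kernel from Lemma 3.6. By Lemmas 3.7 and 3.8 some power of it
is $1$-connected, and by Lemma 3.9 the $m$-th power $(g,K)$ of the latter
kernel is $m$-connected. Fix $x_0\in X$ and put $\Phi(t)=g(t)x_0$,
$W=K(x_0,\cdot)$.

In general $X$ is dominated by the simply connected variety $K(x_0,\cdot)$,
where $K$ is any kernel. By (a) and (b), the image of the fundamental group
under a dominant morphism of smooth connected varieties has finite index. So
$\pi_1(X)$ is finite, and the universal covering $\tilde X\to X$ is a finite
\'etale morphism. The $\C_+$-actions lift to $\tilde X$, which is therefore
flexible. Compose the morphism constructed for $\tilde X$ with the covering.
Both the fiber over $x$ and the space of paths ending at $x$ are the disjoint
unions of the corresponding spaces for the points of $\tilde X$ over $x$. Hence
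the comparison mapping remains $m$-connected. \QED

\noin {\bf 4. Technical Facts.} \vs

In this section we construct the flexible varieties to which Theorem 3.2 will
be applied. By a {\sl smooth complete intersection} we mean a nonempty set
$\{f_1=\dots=f_r=0\}\subset\C^n$, $r\ge1$, such that the differentials of the
polynomials $f_i$ are linearly independent at each of its points. The first
lemma is standard. \vs

{\bf Lemma 4.1} {\sl For every smooth connected quasi-projective variety $Y$
there is a morphism from a smooth complete intersection to $Y$ which is a
homotopy equivalence.} \vs

{\sl Proof.} By \cite[Lemme 1.5]{Jo} there is a bundle of affine spaces
$Y_1\to Y$ with affine total space. Let $Y_2$ be the total space of the normal
bundle of a closed embedding of $Y_1$ in an affine space. Exact sequences of
vector bundles on affine varieties split, so the tangent bundle of $Y_2$ is
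trivial. Hence the normal bundle of a closed embedding $Y_2\subset\C^n$ is
stably trivial, and it becomes trivial when $n$ is increased.

Choose $f_1,\dots,f_r$ in the ideal $I$ of $Y_2$ which give a basis of $I/I^2$.
Their zero set is a disjoint union of $Y_2$ and a closed set $Y_3$. Let $g$ be
a polynomial equal to $1$ on $Y_2$ and to $0$ on $Y_3$. The equations $f_i=0$,
$wg=1$ define a smooth complete intersection in $\C^n\times\C_w$ which is
isomorphic to $Y_2$. \QED

For a connected smooth complete intersection
$Y=\{f_1=\dots=f_r=0\}\subset\C^n$ put
$$Y^+=\{(x,v,u)\in\C^n\times\C\times\C^r\mid f_i(x)=vu_i,\ i=1,\dots,r\}.$$
This is the deformation of $\C^n$ to the normal bundle of $Y$. The next lemma
is the topological form of the description given in \cite{ADO}. \vs

{\bf Lemma 4.2} {\sl The variety $Y^+$ is a connected smooth complete
intersection of dimension $n+1$. The function $v$ has $0$ as a regular value,
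and $\{v=0\}=Y\times\C^r$. There is a homotopy equivalence of $Y^+$ with the
join $Y*S^1\simeq\Sigma^2Y$ under which $\{v=0\}$ corresponds to $Y$. In
particular, the embedding of $\{v=0\}$ is null-homotopic.} \vs

{\sl Proof.} The Jacobi matrix of the equations has rank $r$ with respect to
$u$ where $v\ne0$, and with respect to $x$ where $v=0$. Thus $Y^+$ is smooth of
pure dimension $n+1$, and $dv\ne0$ along $D=\{v=0\}=Y\times\C^r$. Since
$Y^+-D\cong\C^n\times\C^*$ and $\dim D=n$, the variety $Y^+$ is irreducible.

By Lemma 3.3, $Y^+$ is the homotopy pushout of $D\leftarrow E\to\hat U$, where
$\hat U$ is the real oriented blowup of $Y^+$ along $D$. The function $v/|v|$
extends to a homotopy equivalence $\hat U\to S^1$, and it identifies $E$ with
$D\times S^1$. The homotopy pushout of the projections
$D\leftarrow D\times S^1\to S^1$ is $D*S^1$. \QED

{\bf Proposition 4.3} {\sl The variety $Y^+$ is flexible.} \vs

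{\sl Proof.} We check transitivity, which suffices by Remark 2.2. For
$a\in\C^n$ the formulas
$$x\mapsto x+sva,\qquad v\mapsto v,\qquad
u_i\mapsto u_i+\frac{f_i(x+sva)-f_i(x)}{v}\qquad(s\in\C)$$
define a $\C_+$-action on $Y^+$. These actions are transitive on each fiber
$v=\mbox{const}\ne0$. So it remains to find, for each point $q$ with $v(q)=0$,
a $\C_+$-action such that $v$ is not constant on the orbit of $q$. Indeed, $v$
is then a nonconstant polynomial on this orbit, and the orbit meets every fiber
of $v$. We find the action by reducing locally to the case $r=1$.

Let $y\in Y$ be the image of $q$, let $d=n-r$, and let $I$ be the ideal of $Y$.
By Lemma 4.2 the coordinate ring of $Y^+$ is
$$R=\C[x,v,I/v]\subset\C[x,v,v^{-1}].$$
Choose generic linear coordinates
$x=(x',z,w)\in\C^d\times\C\times\C^{r-1}$. Then $x':Y\to\C^d$ is finite, and
therefore flat. Its fiber through $y$ is reduced by Bertini's theorem, and $z$
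separates the points of this fiber. Let $\delta$ be their number. By
Nakayama's lemma there is $\Delta\in\C[x']$ with $\Delta(y)\ne0$ such that
$1,z,\dots,z^{\delta-1}$ is a basis of $\C[Y][1/\Delta]$ over
$\Lambda=\C[x'][1/\Delta]$. Consequently
$$I[1/\Delta]=(h,\ w_1-g_1,\ \dots,\ w_{r-1}-g_{r-1})$$
for some $h,g_j\in\Lambda[z]$ with $h$ monic. Since the fiber is reduced,
$h_z(y)\ne0$, where $h_z=\partial h/\partial z$.

Put $\eta_0=h/v$ and $\eta_j=(w_j-g_j)/v$. Then $R[1/\Delta]$ is a quotient of
the ring
$$\Lambda[z,v,\eta_0,\eta_1,\dots,\eta_{r-1}]/(h-v\eta_0).$$
Both rings are domains of dimension $n+1$, so they coincide. Define a
$\Lambda$-derivation of this ring by
$$\partial z=\eta_0,\qquad\partial v=h_z,\qquad
\partial\eta_j=0\quad(0\le j\le r-1).$$
It annihilates $h-v\eta_0$, and it is locally nilpotent since it is
triangular. The ring $R$ is finitely generated and $\partial\Delta=0$. Hence
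for large $l$ the derivation $\Delta^l\partial$ preserves $R$ and is locally
nilpotent on it. For the corresponding $\C_+$-action the derivative of $v$ at
$q$ is $\Delta(y)^lh_z(y)\ne0$. \QED

The last lemma is due to Gromov \cite{Gr} and Winkelmann \cite{Wi}; we recall
its short proof. \vs

{\bf Lemma 4.4} {\sl If $Z\subset\C^n$ is a closed subvariety of codimension at
least $2$, then $\C^n-Z$ is flexible.} \vs

{\sl Proof.} Let $x_0\notin Z$. For a generic vector $a$ the projective line
through $x_0$ in the direction $a$ misses the projective closure of $Z$. Then
the projection $\rho:\C^n\to\C^n/\C a$ maps $Z$ onto a closed set which does
not contain $\rho(x_0)$. Take a polynomial $h$ which vanishes on $\rho(Z)$ and
equals $1$ at $\rho(x_0)$. The action $x\mapsto x+s\,h(\rho(x))\,a$ fixes $Z$
and has velocity $a$ at $x_0$. \QED

\noin {\bf 5. Main results.} \vs

We begin with a slightly more precise form of Theorem C. \vs

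{\bf Theorem 5.1} {\sl Let $X$ be flexible, or irreducible and covered by open
subsets isomorphic to $\C^n$, $n\ge1$.

{\rm (i)} For every $k\ge1$ there is a morphism $\Phi:\C^N\to X$ with the
following property. Let $Y\subset X$ be any smooth locally closed subvariety of
pure codimension $c\le k$. Then the restriction $\varphi$ of $\Phi$ to a
generic affine subspace of dimension $k$ is transversal to $Y$, and the
comparison mapping $\varphi^{-1}(Y)\to F(Y)$ is $(k-c)$-connected.

{\rm (ii)} For every family of hypersurfaces $\{H_p\}$ in $X$ there is a
morphism $\varphi:\C^2\to X$ such that the comparison mapping induces an
isomorphism $\pi_1(\C^2-\varphi^{-1}(H_p))\to\pi_1(F(X-H_p))$ for all $p$.} \vs

{\sl Proof.} Suppose first that $X$ is flexible.

(i) Take $\Phi$ and $W$ from Theorem 3.2 with $m=k$. The variety
$V=W\cap\Phi^{-1}(Y)$ is smooth over $Y$ and has pure codimension $c$ in
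$\C^N$. The comparison mapping $V\to F(Y)$ is a mapping of tame spaces over
$Y$, and it is $k$-connected on each fiber. By Lemma 3.4, applied over each
component of $Y$, it is $k$-connected. A generic affine subspace $L$ of
dimension $k$ lies in $W$, so $\varphi^{-1}(Y)=L\cap V$. It remains to apply
(d).

(ii) Take $m=2$. By the argument just given with $Y=X-H_p$, and by (a), the
comparison mapping induces an isomorphism
$$\pi_1(\C^N-\Phi^{-1}(H_p))\cong\pi_1(W-\Phi^{-1}(H_p))\to\pi_1(F(X-H_p))$$
for every $p$. Each $H_p$ is locally principal and $\Phi$ is surjective. Hence
$\{\Phi^{-1}(H_p)\}$ is a family of hypersurfaces in $\C^N$. Take $\psi$ from
(e) and put $\varphi=\Phi\circ\psi$.

Now let $X$ be covered by affine spaces. For $n=1$ it is $\C$ or
$\mathbb{P}^1$, and these are flexible. For $n\ge2$ let $\pi:\hat X\to X$ be
the universal torsor, a principal bundle under an algebraic torus. By
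\cite{APS} the group generated by the $\C_+$-actions is transitive on $\hat X$,
so $\hat X$ is flexible. Since $\pi$ is smooth and is a fibration, the homotopy
fibers of $\pi^{-1}(Y)\hookrightarrow\hat X$ and $Y\hookrightarrow X$ are
homotopy equivalent. Apply the flexible case to $\pi^{-1}(Y)$ and to
$\{\pi^{-1}(H_p)\}$, and compose with $\pi$. \QED

{\bf Theorem 5.2} {\sl Let $Y$ be a smooth connected quasi-projective variety
and let $d,c\ge1$. There are a smooth complete intersection
$V\subset\C^{d+c}$ of dimension $d$ and a $d$-connected mapping
$$V\to Y\times\Omega\Sigma^{2c}Y$$
whose first component is a morphism. If $2c\ge d$, then this morphism
$V\to Y$ is $d$-connected.} \vs

{\sl Proof.} By Lemma 4.1 we may assume that $Y$ is a smooth complete
intersection, given by $r$ equations. Put $X_0=Y$ and $X_j=X_{j-1}^+$, and let
$v_j$ be the coordinate $v$ introduced at the $j$-th step. By Lemma 4.2 and
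Proposition 4.3 the variety $X=X_c$ is flexible and homotopy equivalent to
$\Sigma^{2c}Y$. The differentials of $v_1,\dots,v_c$ are independent along
$$D=\{v_1=\dots=v_c=0\}=Y\times\C^{rc}\subset X.$$
The embedding $D\hookrightarrow X$ factors through $\{v_c=0\}$, so it is
null-homotopic. Therefore $F(D)$ is fiber homotopy equivalent to
$D\times\Omega X$.

Apply Theorem 5.1(i) to $D$ with $k=d+c$, and put $V=\varphi^{-1}(D)$. By
transversality $V$ is the smooth complete intersection given by the $c$
polynomials $v_j\circ\varphi$. The mapping
$V\to F(D)\simeq Y\times\Omega\Sigma^{2c}Y$ is $d$-connected, and its first
component is the morphism $V\to D\to Y$. Finally, $Y$ is connected, so
$\Omega\Sigma^{2c}Y$ is $(2c-1)$-connected. Hence the projection of the product
to $Y$ is $2c$-connected. \QED

For $d=2$ and $c=1$ we get a smooth connected surface $V\subset\C^3$ and a
morphism $V\to Y$ which is an isomorphism on fundamental groups. This is
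Theorem A. Theorem B is contained in \vs

{\bf Theorem 5.3} {\sl Let $H\subset\C^n$ be a hypersurface with reduced
equation $f=0$. There is a polynomial mapping $\varphi:\C^2\to\C^n$ such that
$0$ is a regular value of $f\circ\varphi$ and, for the nonsingular curve
$C=\varphi^{-1}(H)$, the homomorphism
$$\varphi_*:\pi_1(\C^2-C)\to\pi_1(\C^n-H)$$
is an isomorphism. The components of $C$ correspond bijectively to the
irreducible components of $H$.} \vs

{\sl Proof.} Let $Z$ be the singular locus of $H$ and put $X=\C^n-Z$. This
variety is flexible by Lemma 4.4 and $2$-connected by (a). Hence $\Omega X$ is
simply connected, and $F(Y)\to Y$ is $2$-connected for every $Y\subset X$.
Apply Theorem 5.1(i) with $k=2$ to $Y_1=\C^n-H$ and $Y_2=H-Z$ simultaneously.
The image of $\varphi$ avoids $Z$ and $\varphi$ is transversal to $Y_2$, so $0$
is a regular value of $f\circ\varphi$. The mapping $\C^2-C\to Y_1$ is
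$2$-connected and the mapping $C\to Y_2$ is $1$-connected, which gives the two
remaining claims. \QED

{\bf Remark 5.4} For $c=1$ and any $d$, Theorem 5.2 gives a smooth hypersurface
$V\subset\C^{d+1}$ with $\pi_i(V)\cong\pi_i(Y)\times\pi_{i+1}(\Sigma^2Y)$ for
$1\le i<d$. We do not know whether the codimension $\lceil d/2\rceil$, which
removes the second factor, is optimal for $d\ge3$. Nor do we know whether
Theorem 5.1 holds for all algebraically elliptic varieties in the sense of
\cite{Gr}, since our proof uses the invertibility of the mappings $g(t)$. \vs

\renewcommand{\refname}{\normalsize\centerline{\bf Bibliography.}}
\end{document}
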